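# Orbital counting in conjugacy classes of mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of conjugates of a non-central mapping class that move a point of Teichmüller space into a ball of radius $R$ is asymptotic to $Ce^{hR/2}$, where $h$ is the dimension of Teichmüller space. We identify $C$ in terms of Thurston volumes. This answers questions of Dowdall and Masur and gives the exact asymptotic count of finite-order mapping classes.

## 1. Introduction

Let $S$ be an orientable surface of finite type with complexity $\xi=3\,\mathrm{genus}-3+\#\text{punctures}\ge2$, and put $h=2\xi$. The mapping class group $G$ acts on Teichmüller space $\mathcal T$, preserving the Teichmüller metric $d$. For $\varphi\in G$ with centralizer $Z$, put
$$N_\varphi(X,Y,R)=\#\{\psi\text{ conjugate to }\varphi:\ d(X,\psi Y)\le R\}.$$

### Previous results

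Athreya, Bufetov, Eskin and Mirzakhani [ABEM] showed that the corresponding count for all of $G$ is asymptotic to a multiple of $e^{hR}$. For conjugacy classes, the following was known.

* Han [H1, H2] proved $N_\varphi\asymp e^{hR/2}$ for Dehn twists, for certain multitwists, and for sufficiently high powers of a pseudo-Anosov map.
* Honaryar [Ho] found asymptotics for a different quantity: the number of conjugates of a pseudo-Anosov map whose axis meets a ball.
* Dowdall and Masur [DM] proved, for closed $S$ and every $\delta>0$, that the number of finite-order elements lies between $K_1e^{hR/2}$ and $K_2e^{(h/2+\delta)R}$. Their general upper bound gives $N_\varphi\le e^{((h+h_\varphi)/2+\delta)R}$ for large $R$, where $h_\varphi$ is the exponent of the pseudo-Anosov support of $\varphi$.

In [DM, §1] they ask whether $N_\varphi\asymp e^{hR/2}$ for every nontrivial $\varphi$, whether $e^{-hR/2}N_\varphi$ converges, and if so to what. For finite-order elements they also ask whether $\delta$ can be removed, whether precise asymptotics hold, and whether the lower bound holds on punctured surfaces.

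### New results

Let $m$ be Thurston measure on the space $\mathcal{MF}$ of measured foliations, let $i$ be intersection number, and let $\mathrm{Ext}$ be extremal length. Define
$$V(\varphi)=m\big(\{\lambda: i(\lambda,\varphi\lambda)\le1\}/Z\big),\qquad \Xi(X,Y)=m\{\lambda:\mathrm{Ext}_X(\lambda)\,\mathrm{Ext}_Y(\lambda)\le1\}.$$
The quotient volume means $\int_{i(\lambda,\varphi\lambda)\le1}\omega\,dm$, where $\omega\ge0$ satisfies $\sum_{z\in Z}\omega(z\lambda)=1$ almost everywhere. We construct such an $\omega$ in §8. By unfolding, the integral does not depend on the choice.

**Theorem A.** *Suppose $\varphi\in G$ acts nontrivially on $\mathcal T$. Then $0<V(\varphi)<\infty$, and for all $X,Y\in\mathcal T$,*
$$N_\varphi(X,Y,R)\sim c_S\,V(\varphi)\,\Xi(X,Y)\,e^{hR/2}\qquad(R\to\infty).$$
*Here $c_S>0$ is the constant in the unrestricted count $\#\{f\in G:d(X,fX)\le R\}\sim c_S\,\Xi(X,X)^2e^{hR}$.*

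The hypothesis excludes only the identity and the hyperelliptic involutions of the closed genus two surface and the twice-punctured torus. These are central, so they must be excluded.

There are finitely many conjugacy classes of finite-order elements, and at least one acts nontrivially. Summing over them gives:

**Corollary B.** *The number of finite-order $\psi\in G$ with $d(X,\psi Y)\le R$ is asymptotic to $C_S\,\Xi(X,Y)e^{hR/2}$, where $0<C_S<\infty$.*

### Method

We follow the scheme of Baumgartner and Pollicott [BP] for hyperbolic groups. They enumerate a conjugacy class by shortest representatives $f$ of the cosets of the centralizer. They write the displacement of $f^{-1}\varphi f$ as twice that of $f$ plus a correction determined by the beginning of $f$. They then count representatives with a given beginning and sum over the beginnings.

In their setting the representatives come from an automaton and the correction is bounded. Here $G$ is not hyperbolic, and the correction $\log i(\lambda,\varphi\lambda)$ can be unbounded even modulo $Z$. We construct representatives using coarse medians (§4), and we prove that the sum over beginnings converges by means of an exponent gap (§§5–6). The use of a nearly fixed point, branch points and a reconstruction argument is also inspired by [DM], although we do not use their complexity length.

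## 2. Background

Fix $X$ and $\varphi$, and write $|f|=d(X,fX)$. Implied constants depend only on $S$, $X$, $\varphi$ and thresholds already fixed.

### Markings

A *domain* is an isotopy class of connected essential subsurfaces other than pairs of pants. We allow $S$ and annuli, and we identify an annulus with its core curve. Two domains are nested ($U\sqsubseteq V$), orthogonal ($U\perp V$, meaning distinct with disjoint representatives), or transverse ($U\pitchfork V$). A boundary annulus of $V$ counts as orthogonal to $V$. A pairwise orthogonal family has at most $\xi$ members. We write $\xi(W)$ for the complexity of a non-annular domain $W$.

A multicurve *cuts* $U$ if it has nonempty projection to the curve graph $\mathcal C(U)$. We write $d_U$ for distance and $(a|b)^U_c$ for the Gromov product of projections to $\mathcal C(U)$.

A *marking* is a complete clean marking [MM2]. The marking graph is locally finite, and $G$ acts on it with finite stabilizers and finitely many orbits. We write $a\approx b$ if $a$ and $b$ are at distance $O(1)$ in this graph.

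Points of $\mathcal T$ are projected to curve graphs through their short markings. Let $o$ be a short marking of $X$. For a marking $a$, choose $f$ with $fo$ nearest to $a$ and set $X_a=fX$. Put $\rho(a,b)=d(X_a,X_b)$.

We use the following standard facts.

**(M1)** [MM1, MM2] The graphs $\mathcal C(U)$ are uniformly hyperbolic, and projections of markings are uniformly coarsely Lipschitz. For a curve $\alpha$ there is an integer signed twist $\mathrm{tw}_\alpha(a,b)$. Up to $O(1)$, it is additive and equivariant, its absolute value is $d_\alpha(a,b)$, and $\mathrm{tw}_\alpha(a,D_\alpha^ka)=k$ for the Dehn twist $D_\alpha$.

**(M2)** [Be, MM2] If $U\pitchfork V$, then $\min\{d_U(a,\partial V),d_V(a,\partial U)\}\le\kappa$ for a uniform $\kappa$. If $\partial V$ cuts $U$ and $d_V(a,b)$ exceeds a uniform constant, then $\partial V$ projects within $O(1)$ of every geodesic from $a$ to $b$ in $\mathcal C(U)$.

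**(M3)** [MM2, R1, CR] Let $[t]_B$ equal $t$ if $t>B$ and $0$ otherwise, and set $\log0=0$. For each large $B$, up to multiplicative and additive constants, the marking distance is $\sum_U[d_U(a,b)]_B$, and $\rho(a,b)$ is
$$\sum_{U\text{ non-annular}}[d_U(a,b)]_B+\sum_\alpha\log[d_\alpha(a,b)]_B .$$
For arbitrary $p,q\in\mathcal T$, the non-annular sum is $O(d(p,q)+1)$. Also $\rho(a,b)=\log i(a,b)+O(1)$, where $i$ is the total intersection number.

**(M4)** [BM] Any three markings have a median $\mathrm{med}(a,b,c)$. It is a marking whose projection to each $\mathcal C(U)$ is within $O(1)$ of a center of the projected triangle.

**(M5)** [BKMM] For a multicurve $\Delta$, let $Q(\Delta)$ be the set of markings whose base contains $\Delta$. The *factors* of $\Delta$ are its annuli and its complementary domains. Every domain not cut by $\Delta$ is nested in exactly one factor. Moreover:

* A marking is at bounded distance from $Q(\Delta)$ if and only if it projects boundedly close to $\Delta$ in every domain cut by $\Delta$.
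* The restrictions of a marking in $Q(\Delta)$ to the factors can be prescribed independently, up to $O(1)$ in annuli.
* A mapping class supported in one factor changes projections to domains in other factors by $O(1)$. These mapping classes generate a group with finitely many orbits on $Q(\Delta)$.

### Teichmüller geodesics

**(T1)** [R2] If $p,q,r$ lie in this order on a geodesic and $U$ is non-annular, then $d_U(p,q)+d_U(q,r)\le d_U(p,r)+O(1)$.

**(T2)** [R1]; see also [GMT, §2.4]. Fix a small $\ell_0$, below the Margulis constant and the systole of $X$. There is $\ell_1>0$ with the following property. Let $\gamma:[0,R]\to\mathcal T$ be a geodesic of constant speed at most one, with endpoints in $GX$. Each curve $\alpha$ has a closed, possibly empty, interval $I_\alpha$ such that its hyperbolic length is at most $\ell_0$ on $I_\alpha$ and at least $\ell_1$ elsewhere. Each component of the complement of $I_\alpha$ has bounded projection to $\mathcal C(\alpha)$.

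Since $\alpha$ has length at least $\ell_1$ at the ends of $I_\alpha$, the product region theorem [Mi1] and Wolpert's lemma give, for $t\in I_\alpha$,
$$d_\alpha(\gamma(0),\gamma(R))\lesssim e^{|I_\alpha|},\qquad d_\alpha(\gamma(0),\gamma(t))\lesssim e^{2|I_\alpha|},\qquad \ell_{\gamma(t)}(\alpha)\gtrsim e^{-2|I_\alpha|}.\tag{1}$$
Each time belongs to at most $\xi$ of the intervals $I_\alpha$.

**(T3)** [LRT, Mk, GM] If $\mu$ is a short marking of $p$, then $\ell_p(c)\lesssim\sum_{\alpha\in\mu}i(c,\alpha)\ell_p(\bar\alpha)$, where the bar exchanges base curves and their transversals. Base curves $\beta$ have bounded length, and $\ell_p(\bar\beta)\lesssim1+\log^+(1/\ell_p(\beta))$. Also
$$\mathrm{Ext}_p(c)\le\tfrac12\ell_p(c)e^{\ell_p(c)/2},\qquad i(c,c')^2\le\mathrm{Ext}_p(c)\mathrm{Ext}_p(c'),\qquad \mathrm{Ext}_p\le e^{2d(p,q)}\mathrm{Ext}_q .$$

### Axes

Fix a pseudo-Anosov map $\theta$. An *axis* will mean a $G$-translate of its Teichmüller axis. For an axis $A$, let $P_A$ be a closest-point projection, and put
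$$d_A(p,q)=d(P_Ap,P_Aq),\qquad \mathrm{ax}(p,q)=\sup_A d_A(p,q),\qquad \mathrm{ax}(f)=\mathrm{ax}(X,fX).$$

**(A1)** [Mi2, ACT] The maps $P_A$ are uniformly coarsely Lipschitz. If $d_A(p,q)$ exceeds a uniform constant, then $[p,q]$ passes within $O(1)$ of every point of $[P_Ap,P_Aq]$, and $d(p,q)\ge d(p,A)+d_A(p,q)-O(1)$.

Together with (T1), this gives
$$d_S(p,a)\ge d_S(p,P_Ap)+d_S(P_Ap,a)-O(1)\qquad(a\in A).\tag{2}$$
Axes embed quasi-isometrically in $\mathcal C(S)$ [MM1]. So $P_A$ coarsely agrees with closest-point projection in $\mathcal C(S)$, and hyperbolicity gives:

**(A2)** If $w$ projects within $O(1)$ of a geodesic from $p$ to $q$ in $\mathcal C(S)$, then $P_Aw$ is within $O(1)$ of $[P_Ap,P_Aq]$.

The action on $\mathcal T$ is statistically convex-cocompact [ACT, §10]. Yang's theorem [Y, Theorem C] therefore provides $C$ such that, for each $g\in G$, the following set has growth exponent less than $h$: the set of $f$ for which $[X,fX]$ never passes within $C$ of both $tX$ and $tgX$, for any $t\in G$. Taking $g$ to be a high power of $\theta$ and using (A2), we get:

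**(A3)** For every $K$ there is $\eta>0$ with $\#\{f:\mathrm{ax}(f)\le K,\ |f|\le r\}=O_K(e^{(h-2\eta)r})$.

## 3. Pairs of markings

Fix a large threshold $B$, and call $U$ *big* for $(a,b)$ if $d_U(a,b)>B$. Join two big domains when they are not orthogonal. Each connected component of this graph fills a domain, and these domains form the *support* of $(a,b)$.

A domain orthogonal to every member of a component is orthogonal to the domain that the component fills. Hence the members of the support are pairwise orthogonal. They are factors of the union $\Delta$ of their boundaries.

**Lemma 3.1.** *Both $a$ and $b$ lie within $O_B(1)$ of $Q(\Delta)$.*

*Proof.* Suppose $\partial W$ cuts $U$, where $W$ is in the support. Then $U$ is not big, and some big $V\sqsubseteq W$ is not orthogonal to $U$. Since $U\not\sqsubseteq V$, the multicurve $\partial V$ cuts $U$. By (M2), it projects near a geodesic from $a$ to $b$ in $\mathcal C(U)$, and this geodesic has length at most $B$. As $\partial V$ is disjoint from $\Delta$, both $d_U(a,\Delta)$ and $d_U(b,\Delta)$ are bounded. Apply (M5). ∎

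Call $(a,b)$ and $(a',b')$ *$E$-parallel* if, in each domain $U$,
$$d_U(a,a'),\,d_U(b,b')\le E\qquad\text{or}\qquad d_U(a,b),\,d_U(a',b')\le E.$$

**Lemma 3.2.** *For $E$-parallel pairs the following hold, with constants depending on $E$.*

1. *If $d_U(a,a')$ and $d_V(a,b)$ are sufficiently large, then $U\perp V$.*
2. *Some $v\in G$ satisfies $va\approx a'$ and $vb\approx b'$.*

*Proof.* (1) In $\mathcal C(U)$ the four markings form two distant clusters, $\{a,b\}$ and $\{a',b'\}$. In $\mathcal C(V)$ the clusters are $\{a,a'\}$ and $\{b,b'\}$. So $U\ne V$. If $U$ and $V$ are not orthogonal, we may assume by symmetry that $\partial V$ cuts $U$. Its projection is far from one of the two $U$-clusters. By (M2), the two markings in that cluster are close in $\mathcal C(V)$, a contradiction.

(2) Take the threshold large enough for (1). Then the supports of $(a,a')$ and $(a,b)$ together form an orthogonal family. Let $\Delta$ be its boundary. A domain cut by $\Delta$ is big for neither pair, so all four markings are close there. By Lemma 3.1, all four are near $Q(\Delta)$, and we may assume they lie in it.

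By (M5), a product of mapping classes supported in the factors carries $a$ near $a'$. Delete the terms belonging to non-annular factors outside the support of $(a,a')$. Then adjust the twists about $\Delta$ so that the resulting element $v$ has $d_\alpha(va,a')=O(1)$ for all $\alpha\in\Delta$. We compare projections.

* In domains nested in a non-annular member of the support of $(a,a')$, the markings $vb,va,a',b'$ are all close.
* In domains nested in any other non-annular factor, $va,a,a'$ are close, and so are $vb,b,b'$.
* For $\alpha\in\Delta$, up to $O(1)$ we have $\mathrm{tw}_\alpha(va,vb)=\mathrm{tw}_\alpha(a,b)=\mathrm{tw}_\alpha(a',b')$.
* In domains cut by $\Delta$, all these markings are close to $\Delta$.

Now (M3) finishes the proof. ∎

The *shape* of a pair of markings is its $G$-orbit. Moving the entries of a pair of known shape by $O(1)$ leaves $O(1)$ possible shapes. Likewise, the shapes of $(a,b)$ and $(b,c)$ leave $O(1)$ possibilities for the shape of $(a,c)$.

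**Lemma 3.3.** *Let $\sigma$ be a marking of a non-annular domain $W$. The number of markings $\sigma'$ of $W$ with $i(\sigma,\sigma')\le L$ is $O(L^{2\xi(W)})$. In particular, there are $O(e^{hr})$ shapes with $\rho\le r$, and $O(e^{hr})$ elements with $|f|\le r$.*

*Proof.* Fix the base of $\sigma'$. The possible transversals of a base curve $\beta$ form at most two orbits under $D_\beta$. The inequality [FM, Proposition 3.4]
$$i(\sigma,D_\beta^k\delta)\ge|k|\,i(\sigma,\beta)\,i(\beta,\delta)-i(\sigma,\delta)$$
shows that $O(L/i(\sigma,\beta))$ of them meet $\sigma$ at most $L$ times. Up to a constant, this is the number of integers $k_\beta\ge1$ with $k_\beta\, i(\sigma,\beta)\le L$.

Summing over bases, the count is at most a constant times the number of integral multicurves $\sum k_\beta\beta$ meeting $\sigma$ at most $\xi L$ times. Dehn–Thurston coordinates bound this by $O(L^{2\xi(W)})$. The last statement follows from (M3). ∎

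## 4. Reduced coset representatives

For a marking $x$, write $x_j=\varphi^jx$. Put $a\wedge b=\mathrm{med}(o,a,b)$.

Consider an iterated meet $a_0\wedge\dots\wedge a_k$ with $k$ bounded. In each $\mathcal C(U)$ it lies near every geodesic $[o,a_j]$, at distance $\min_j(a_j|a_{j+1})_o^U+O(1)$ from $o$. Thus $\wedge$ is commutative and associative up to $\approx$. Since $\varphi o\approx o$, it also commutes with bounded powers of $\varphi$ up to $\approx$.

**Proposition 4.1.** *Every coset in $Z\backslash G$ contains an element $f$ for which $x=fo$ satisfies, with uniform constants,*

* **(R1)** $\min_{0\le j<\xi}(x_j|x_{j+1})_o^U=O(1)$ *for every domain $U$; equivalently, $x_0\wedge\dots\wedge x_\xi\approx o$;*
* **(R2)** $\min_{0\le j\le\xi}d_\alpha(o,x_j)=O(1)$ *for every curve $\alpha$.*

We call such an $f$ *reduced*.

*Proof.* **Step 1.** We claim there is $B$, independent of $x$, with this property: if $d_U(o,x_j)>B$ for $0\le j\le\xi$, then the $\varphi$-orbit of $U$ consists of at most $\xi$ pairwise orthogonal domains.

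Each domain $V=\varphi^{-j}U$ with $0\le j\le\xi$ has $d_V(o,x)\ge B-O(1)$. Suppose two of them are transverse. By (M2) we can name them $V_0$ and $V_1=\varphi^kV_0$, with $0<|k|\le\xi$, so that $d_{V_0}(x,\partial V_1)\le\kappa$. Then $d_{V_0}(o,\partial V_1)\ge B-O(1)$, and hence $d_{V_1}(o,\partial V_0)\le\kappa$.

Put $V_l=\varphi^{kl}V_0$. Translating the last inequality gives $d_{V_0}(o,\partial V_{-1})=O(1)$. Therefore
$$d_{V_l}(\partial V_{l-1},\partial V_{l+1})\ge B-O(1)\qquad(l\in\mathbb Z).$$
By (M2), for any marking $a$, the inequality $d_{V_l}(a,\partial V_{l-1})\le\kappa$ propagates from $l$ to $l+1$. Similarly, $d_{V_l}(a,\partial V_{l+1})\le\kappa$ propagates from $l$ to $l-1$.

The $V_l$ are distinct. Otherwise the sequence is periodic, and propagation from $l=1$ gives $d_{V_0}(a,\partial V_{-1})\le\kappa$ for every $a\in Q(\partial V_0)$. This contradicts (M5).

Applying propagation to $o$ and to $\varphi^{kn}x$ gives $d_{V_l}(o,\varphi^{kn}x)\ge B-O(1)$ for $1\le l\le n$. The marking distance from $o$ to $\varphi^{kn}x$ is $O(n)+O_x(1)$. Letting $n\to\infty$ in (M3) bounds $B$ independently of $x$.

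So for large $B$, no two of our $\xi+1$ domains are transverse. Being homeomorphic, they are not strictly nested. They cannot be pairwise orthogonal, so two coincide, and the claim follows.

**Step 2.** Start with any representative and put $y=x_0\wedge\dots\wedge x_\xi$. We show that $\varphi y\approx y$.

Fix $U$, and set $s_j=(x_j|x_{j+1})^U_o$. The projections of $y$ and $\varphi y$ lie near $[o,x_1]$. Up to $O(1)$, their distances from $o$ are $\min_{0\le j<\xi}s_j$ and $\min_{1\le j\le\xi}s_j$. If $U$ has period $k\le\xi$, then $s_{j+k}=s_j+O(1)$, so these minima agree up to $O(1)$. Otherwise both are bounded, by Step 1. Thus $\varphi y\approx y$.

Choose $u$ with $uo\approx y$. Then $u^{-1}\varphi u$ lies in a fixed finite set, so $u$ lies in a fixed finite union of cosets $Zu_i$. Hence $y\approx zo$ for some $z\in Z$. Replacing $x$ by $z^{-1}x$ gives (R1).

**Step 3.** Take $B'\gg B$, and suppose $d_\alpha(o,x_j)>B'$ for all $0\le j\le\xi$. If $\alpha$ cuts $U$, then by (M2) it projects near every $[o,x_j]$ in $\mathcal C(U)$. So (R1) gives
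$$d_U(o,\alpha)=O(1),\tag{3}$$
with a constant independent of $B'$.

Let $\Delta$ be the union of the $\varphi$-orbits of all such curves. These orbits have size at most $\xi$. Hence each $\alpha\in\Delta$ satisfies (3) and $d_\alpha(o,x)\ge B'-O(1)$. If $\alpha,\beta\in\Delta$ crossed, both $d_\alpha(x,\beta)$ and $d_\beta(x,\alpha)$ would be large, contradicting (M2). So $\Delta$ is a $\varphi$-invariant multicurve.

Choose a multitwist $z$ about $\Delta$, with exponents constant on each orbit, such that $d_\alpha(zo,x)=O(1)$ for one curve $\alpha$ in each orbit. Then $z\in Z$, and $d_{\varphi^j\alpha}(zo,x_j)=O(1)$ for $0\le j\le\xi$. By (3) and (M5), $zo$ and $o$ are close in every domain except the annuli of $\Delta$. Thus $z^{-1}x$ satisfies both (R1) and (R2). ∎

## 5. The exponent gap

**Theorem 5.1.** *For every $K$,*
$$\limsup_{R\to\infty}\frac1R\log\#\{\psi\text{ conjugate to }\varphi:\ \mathrm{ax}(\psi)\le K,\ |\psi|\le R\}<\frac h2 .$$

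Write such a $\psi$ as $f^{-1}\varphi f$ with $f$ reduced, and put $x=fo$. It suffices to count the shapes of $(x,o)$. We will cut a path from $x_0$ to $x_1$ into links. Apart from twists and small errors, the links fall into two classes, and either class alone determines the shape of $(x,o)$.

Throughout this section, $\varepsilon=2^{-k}$ is a small parameter. **Implied constants do not depend on $\varepsilon$ unless indicated.**

### 5.1. A monotone path and a time scale

Let $\gamma:[0,R]\to\mathcal T$ be the constant-speed geodesic from $fX$ to $\varphi fX$. Define $\mu(t)$ from a short marking of $\gamma(t)$ by twisting about each $\alpha$ with $t\in I_\alpha$, so that $d_\alpha(\mu(t),x_0)=O(1)$. Take $\mu(0)=x_0$ and $\mu(R)=x_1$.

In $\mathcal C(\alpha)$, the marking $\mu(t)$ is near $x_0$ for $t\le\max I_\alpha$, and near $x_1$ afterwards. Together with (T1), this shows that $\mu$ is *monotone*: in every $\mathcal C(U)$ it stays within $O(1)$ of $[x_0,x_1]$ and moves forward up to $O(1)$.

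Let $n_l=\#\{\alpha:|I_\alpha|>2^{-l}R\}$. Since $\sum|I_\alpha|\le\xi R$, we have $\sum_l2^{-l}n_l\le2\xi$. So some $l\in[2k,2k+2\xi\varepsilon^{-2}]$ has $2^{-l}n_l\le\varepsilon^2$. Put
$$n=\varepsilon2^l,\qquad T=R/n,\qquad \mu_i=\mu(iT).$$
Then $1/\varepsilon\le n\le O_\varepsilon(1)$. We assume $R$ is so large that $\varepsilon T\ge1$.

Call $\alpha$ *persistent* if $|I_\alpha|>\varepsilon T$. There are at most $\varepsilon n$ persistent curves. The intervals $[iT,(i+1)T]$ are the *steps*. Fix a large threshold $B_0$, and call a domain *big in step $i$* if $d_U(\mu_i,\mu_{i+1})>B_0$.

### 5.2. Good steps

For $0\le j\le\xi$, put
$$q_j=x_{-j}\wedge\dots\wedge x_0,\qquad q'_j=x_1\wedge\dots\wedge x_{j+1}.$$
These markings and $o$ are the *reference markings*.

Fix a reference marking $z$. Put $\bar z=\mathrm{med}(x_0,x_1,z)$ and $s_U(a)=d_U(x_0,a)$. A big domain $U$ in step $i$ has

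* type $-$ if $s_U(\bar z)-s_U(\mu_i)>B_0/3$;
* type $+$ if $s_U(\mu_{i+1})-s_U(\bar z)>B_0/3$.

By monotonicity it has at least one type. The step is *$z$-mixed* if there are crossing curves $u\sqsubseteq U$ and $v\sqsubseteq V$, with $U$ of type $+$ and $V$ of type $-$.

**Lemma 5.2.** *If $B_0$ is sufficiently large, there are $O(1)$ $z$-mixed steps.*

*Proof.* Suppose $U$ has type $+$ in step $i$, and $V$ has type $-$ in a later step. Put $w=\mu_{i+1}$, $a=\mathrm{med}(x_0,w,\bar z)$ and $b=\mathrm{med}(x_1,w,\bar z)$. In each curve graph, $a$ is near the earlier of $w$ and $\bar z$, and $b$ is near the later. So $(a,w)$ and $(\bar z,b)$ are parallel, with a constant independent of $B_0$. Both $d_U(a,w)$ and $d_V(a,\bar z)$ are at least $B_0/3-O(1)$. Lemma 3.2 gives $U\perp V$.

The successive mixed steps therefore give curves $u_r,v_r$ with $i(u_r,v_r)>0$ and $i(u_r,v_s)=0$ for $r<s$. The subsurfaces filled by $u_1,\dots,u_r$ strictly increase with $r$. The length of such a chain is bounded in terms of $S$. ∎

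A step is *bad* if it is mixed for some reference marking, or if it contains an endpoint of $I_\alpha$ for some persistent $\alpha$. Otherwise it is *good*. There are $O(\varepsilon n)$ bad steps.

For a good step $i$, let $\Gamma_i$ be the multicurve of persistent curves whose intervals contain that step. Then
$$\sum_{\alpha\text{ persistent}}|I_\alpha|\le T\sum_{i\text{ good}}|\Gamma_i|+O(\varepsilon R).\tag{4}$$
A curve in $\Gamma_i$ is not big in step $i$. It also cuts no big domain, because it lies in the bases of both $\mu_i$ and $\mu_{i+1}$. So it is orthogonal to every member of the support of $(\mu_i,\mu_{i+1})$.

### 5.3. Links

We refine $\mu_0,\dots,\mu_n$ to a chain with $O(n)$ consecutive pairs, called *links*.

**In a bad step**, list in order the times $t\in[iT,(i+1)T)$ that equal $\max I_\alpha$ for some persistent $\alpha$. At each such time insert $\mu(t)$. Then twist about the corresponding curves $\alpha$, one at a time, to move the projection to $\mathcal C(\alpha)$ from near $x_0$ to near $x_1$. Each of these moves is a *twist link*. The remaining links of the step are *error links*.

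Each such error link has $\rho=O(T)$. Indeed, its non-annular sum in (M3) is $O(T)$. For a large threshold, an annulus $\alpha$ contributes only if it is not persistent, $I_\alpha$ meets the step, and $|I_\alpha|\ge1$. By (1) it contributes $O(|I_\alpha|)$, and these intervals have total length at most $\xi(T+2\varepsilon T)$. There are $O(\varepsilon n)$ error links in bad steps.

**In a good step**, let $\Delta$ be the boundary of the support of $(\mu_i,\mu_{i+1})$. Lemma 3.1 gives $a^-,a^+\in Q(\Delta)$ with $a^-\approx\mu_i$ and $a^+\approx\mu_{i+1}$. Start from $a^-$ and replace its restriction by that of $a^+$ on one member $W$ of the support at a time.

If $W$ is non-annular, call the resulting link a *letter with domain $W$*. If $W$ is an annulus, it is not persistent, so the link has $\rho=O(\varepsilon T)$. We count these annular links, and the two bounded links joining the ends to $\mu_i$ and $\mu_{i+1}$, as error links.

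In total, the bounds for $\rho+1$ on all error links add up to $O(\varepsilon R)$.

By monotonicity and (A2), every letter $(a,a')$ has $\mathrm{ax}(X_a,X_{a'})\le K+O(1)$. Choose $\eta\le1/(\xi+1)$ as in (A3) for this bound. It is independent of $\varepsilon$. Define the *weight* of a non-annular domain by
$$w(S)=\xi-\eta,\qquad w(W)=\xi(W)\quad(W\ne S).$$
In each good step, summing over its letters,
$$\sum_Ww(W)+(1-\eta)|\Gamma_i|\le\xi-\eta.\tag{5}$$
To see this, note that orthogonality gives $\sum\xi(W)+|\Gamma_i|\le\xi$. This proves (5) when $\Gamma_i\ne\emptyset$. If $\Gamma_i=\emptyset$, then either the only domain is $S$, or $\sum\xi(W)\le\xi-1$.

**Lemma 5.3.** *Given $T$, $\varepsilon$ and $\xi(W)$, there are at most $\exp(2w(W)T+O(\varepsilon T))$ possible shapes for a letter with domain $W$.*

*Proof.* Let $(a,a')$ be such a letter in step $i$. Let $\sigma$ and $\sigma'$ be the restrictions of $a$ and $a'$ to $W$. Each curve $c$ of $\sigma$ has bounded intersection with $\mu_i$ and is disjoint from $\Gamma_i$.

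Let $\tau$ be the multitwist used to define $\mu_i$, so that $\mu_i$ is a short marking of $\tau\gamma(iT)$. If a base curve $\beta$ crosses $c$, then either $iT\notin I_\beta$ or $\beta$ is not persistent. In both cases its length is $\gtrsim e^{-2\varepsilon T}$. By (T3), $c$ has hyperbolic length $O(\varepsilon T)$ on $\tau\gamma(iT)$, and hence extremal length at most $e^{O(\varepsilon T)}$ there.

The twists of $\tau$ about $\Gamma_i$ fix $c$. Its other twists have exponents $O(e^{2\varepsilon T})$ by (1). They are supported in collars of modulus bounded below, so they move $\gamma(iT)$ a distance $O(\varepsilon T)$. Thus $\mathrm{Ext}_{\gamma(iT)}(c)\le e^{O(\varepsilon T)}$.

The same holds for the curves of $\sigma'$ at $\gamma((i+1)T)$. By (T3),
$$i(\sigma,\sigma')\le e^{T+O(\varepsilon T)}.$$
There are finitely many $G$-orbits of pairs $(a,W)$. The data $a,W,\sigma'$ leave $O(1)$ choices for $a'$. Lemma 3.3 now proves the claim for $W\ne S$. For $W=S$, we have $\rho(a,a')\le T+O(\varepsilon T)$ by (M3), and we apply (A3). ∎

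For a letter $(a,a')$, say that a marking $z$ is *ahead* if $(a|z)^U_{a'}=O(1)$ for all $U$. Say that it is *behind* if $(a'|z)^U_a=O(1)$ for all $U$.

**Lemma 5.4.** *Each reference marking is ahead of or behind each letter. If $o$ is behind, so is every $q_j$. If $o$ is ahead, so is every $q'_j$.*

*Proof.* Let $W$ be the domain of the letter. Two non-orthogonal domains contain crossing curves unless they are the same annulus. The step is not mixed, and the big domains filling $W$ form a connected graph that is not a single annulus. Hence they all have exactly one type, and it is the same for all of them.

If none has type $+$, the reference marking is ahead in all these domains. If none has type $-$, it is behind in all of them. In every other domain $d_U(a,a')=O(1)$, so both conditions hold.

By monotonicity, $x_0$ is behind and $x_1$ is ahead. In every curve graph, $q_j$ lies near $[o,x_0]$ and $q'_j$ lies near $[o,x_1]$. Hyperbolicity gives the last two statements. ∎

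For each letter, label each reference marking "ahead" or "behind", consistently with Lemma 5.4. Call the letter *inward* if $o$ is labelled ahead, and *outward* otherwise.

### 5.4. Twist data

Put $t(\beta)=\mathrm{tw}_\beta(o,x)$. Then $\mathrm{tw}_\beta(o,x_j)=t(\varphi^{-j}\beta)+O(1)$ for bounded $j$. By (1),
$$|t(\varphi^{-1}\beta)-t(\beta)|\lesssim e^{|I_\beta|}.\tag{6}$$

Form a graph on the set of curves with one edge $\beta\to\varphi^{-1}\beta$ for each $\beta$. Give this edge the weight $\lceil|I_\beta|\rceil$. By (R2), every $\xi+1$ consecutive vertices include one where $t=O(1)$. Cutting at those vertices divides each orbit into *arcs* of at most $\xi+1$ edges, with $t=O(1)$ at both ends. The two ends may coincide.

Keep the $O(\varepsilon n)$ arcs that contain some $\varphi^j\alpha$ with $\alpha$ persistent and $|j|\le\xi$. The *twist data* are the values of $t$ on these arcs.

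On one arc, $t$ is determined by its two end values and its increments along all edges except a heaviest one. The omitted edge carries at least a fraction $1/(\xi+1)\ge\eta$ of the weight of the arc. By (4), the total weight of the retained arcs is at most $T\sum_{i\text{ good}}|\Gamma_i|+O(\varepsilon R)$. So, by (6), once the arcs are given as an abstract weighted graph, the number of possible twist data is at most
$$\exp\Big((1-\eta)T\sum_{i\text{ good}}|\Gamma_i|+O(\varepsilon R)\Big).\tag{7}$$

### 5.5. Reconstruction

The *pattern* of $f$ records:

* the number $n$, the good steps, and the numbers $|\Gamma_i|$;
* the kind and step of every link, and the complexity and labels of every letter;
* the abstract weighted graph of retained arcs, with the positions of the curves $\varphi^j\alpha$, $|j|\le\xi$, for each twist link about a curve $\alpha$.

There are at most $R^{O_\varepsilon(1)}$ patterns.

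**Lemma 5.5.** *The pattern, the twist data, and the shapes of the inward letters leave at most $e^{O(\varepsilon R)}$ possibilities for the shape of $(x,o)$. The same holds with outward letters in place of inward letters.*

*Proof.* For $0\le j<\xi$, put $F_j(a)=q_j\wedge a$. Then
$$F_j(x_0)\approx q_j,\qquad F_j(x_1)\approx\varphi q_{j+1}.$$
The sequence $q_0,\varphi q_1,\dots,\varphi^\xi q_\xi$ starts at $x$ and, by (R1), ends near $o$. So it suffices to determine the shape of $(F_jx_0,F_jx_1)$ for each $j$. We do this by applying $F=F_j$ to every link $(a,a')$ of our chain.

In each curve graph, $F$ is coarsely the closest-point projection to $[o,q_j]$. In particular,
$$d_U(Fa,Fa')\le d_U(a,a')+O(1).\tag{8}$$

*Error links.* By (8) and (M3), $\rho(Fa,Fa')\lesssim\rho(a,a')+1$. By Lemma 3.3, the images of all the error links together have at most $e^{O(\varepsilon R)}$ possible lists of shapes.

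*Twist links.* Suppose the link twists about $\alpha$. By (8), all projection distances of $(Fa,Fa')$ are bounded except possibly in $\alpha$. By Lemma 3.1, either $Fa\approx Fa'$, or the pair is within $O(1)$ of $(b,D_\alpha^rb)$, where $b\in Q(\alpha)$ and $r=\mathrm{tw}_\alpha(Fa,Fa')$.

In the twist coordinate, medians are medians of real numbers up to $O(1)$, and $a,a'$ are near $x_0,x_1$. So the twist data determine $r$ up to $O(1)$. There are finitely many orbits of pairs $(b,\alpha)$, so $O(1)$ shapes are possible.

*Letters.* If $o$ and $q_j$ have the same label, then $a$ and $a'$ have nearby projections to $[o,q_j]$ in every curve graph. Hence $Fa\approx Fa'$. By Lemma 5.4, this covers all outward letters.

Otherwise $o$ is ahead and $q_j$ is behind. Wherever $d_U(a,a')$ is large, $[o,q_j]$ passes near both $a$ and $a'$. Together with (8), this shows that $(Fa,Fa')$ is $O(1)$-parallel to $(a,a')$. The letter is inward, so its shape is given. Lemma 3.2 leaves $O(1)$ possible shapes for its image.

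Concatenating the $O(n)$ images costs a further factor $e^{O(n)}\le e^{O(\varepsilon R)}$. This proves the first statement.

For the second, use $F'_j(a)=q'_j\wedge a$. Now $F'_j(x_1)\approx q'_j$ and $F'_j(x_0)\approx\varphi^{-1}q'_{j+1}$. The sequence $\varphi^{-j}q'_j$ runs from $x_1$ to near $o$, and Lemma 5.4 shows that $F'_j$ collapses the inward letters. The same argument determines the shape of $(x_1,o)$. This is the shape of $(x,\varphi^{-1}o)$, and $\varphi^{-1}o\approx o$. ∎

*Proof of Theorem 5.1.* Fix a pattern. Either the inward or the outward letters carry at most half of the total letter weight. By Lemma 5.3, that class has at most
$$\exp\Big(T\sum_{\text{all letters}}w(W)+O(\varepsilon R)\Big)$$
possible lists of shapes. Multiply by (7), and apply Lemma 5.5 and (5). The number of $f$ with the given pattern is at most $\exp((\xi-\eta)R+O(\varepsilon R))$.

There are polynomially many patterns, so the upper limit in the theorem is at most $\xi-\eta+O(\varepsilon)$. Let $\varepsilon\to0$. ∎

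## 6. Summing over beginnings

Let $\mathrm{mid}(p)$ be the midpoint of $[p,\varphi p]$. This defines a $Z$-equivariant map $\mathcal T\to\mathcal T$.

**Lemma 6.1.** *There is $K$ such that for every reduced $f$ there is $u\in G$ for which $\psi_0=u^{-1}\varphi u$ satisfies*
$$\mathrm{ax}(\psi_0)\le K,\qquad |f^{-1}\varphi f|\ge2|u^{-1}f|+|\psi_0|-O(1),\qquad d(\mathrm{mid}(fX),uX)\le|\psi_0|+O(1).$$

*Proof.* Put $p=fX$. Since $\varphi$ acts isometrically on $\mathcal C(S)$, the products $(x_j|x_{j+1})^S_o$ in (R1) agree up to $O(1)$. So $X$ projects near a geodesic from $p$ to $\varphi p$ in $\mathcal C(S)$. By (A2),
$$P_AX\text{ is within }O(1)\text{ of }[P_Ap,P_A\varphi p]\quad\text{for every axis }A.\tag{9}$$

Fix a large $K_1$. If $\mathrm{ax}(X,p)\le K_1$, then $\mathrm{ax}(p,\varphi p)\le2K_1+O(1)$, and $u=f$ works.

Otherwise, among the axes with $d_A(X,p)>K_1$, choose $A$ minimizing $d(X,A)$ to within $1$. Let $y\in A$ be the point at distance $K_1/2$ from $P_AX$ in the direction of $P_Ap$. By (A1), $y$ is near $[X,p]$. Applying (9) and (A1) to $A$ and to $\varphi A$ shows that $[p,\varphi p]$ passes near both $y$ and $\varphi y$.

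By (2), $d_S(X,y)$ is large when $K_1$ is large. In $\mathcal C(S)$, the point $y$ lies near $[X,p]$ and $\varphi y$ lies near $[X,\varphi p]$. By (T1), $[p,\varphi p]$ therefore passes $y$ first. Since $d(p,y)=d(\varphi y,\varphi p)$, we obtain
$$d(p,\varphi p)\ge2d(p,y)+d(y,\varphi y)-O(1),\qquad d(\mathrm{mid}(p),y)\le d(y,\varphi y)+O(1).$$

Suppose $d_{A'}(X,y)>K_2$ for some axis $A'$, where $K_2\gg K_1$. Then (A2) gives $d_{A'}(X,p)>K_1$. By (A1),
$$d(X,A')+K_2-O(1)\le d(X,y)\le d(X,A)+K_1/2,$$
which contradicts the choice of $A$. So $\mathrm{ax}(X,y)\le K_2$, and hence $\mathrm{ax}(y,\varphi y)\le2K_2+O(1)$.

All axes lie in a bounded neighborhood of $GX$. Choose $u$ with $d(uX,y)=O(1)$. ∎

**Proposition 6.2.** *We have $N_\varphi(X,X,R)=O(e^{hR/2})$. Moreover, there are numbers $\delta_k\to0$ such that, for all $R$, at most $\delta_ke^{hR/2}$ cosets $Zf$ satisfy*
$$|f^{-1}\varphi f|\le R\quad\text{and}\quad d(\mathrm{mid}(fX),ZX)>k.$$

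*Proof.* Both conditions depend only on the coset, so take $f$ reduced and apply Lemma 6.1. The conjugate $f^{-1}\varphi f$ is determined by $\psi_0$ and $u^{-1}f$. By Lemma 3.3, each $\psi_0$ accounts for $O(e^{h(R-|\psi_0|)/2})$ conjugates. Theorem 5.1 gives
$$\sum_{\substack{\psi_0\text{ conjugate to }\varphi\\ \mathrm{ax}(\psi_0)\le K}}e^{-h|\psi_0|/2}<\infty.$$
This proves the first statement. The midpoint condition forces $|\psi_0|\ge k-O(1)$, so the second statement follows by taking tails of the series. ∎

## 7. Behavior at infinity

Identify $\mathcal{PMF}$ with $\{\mathrm{Ext}_X=1\}$. Define a finite measure $\nu$ on it by $dm(t\lambda)=ht^{h-1}dt\,d\nu(\lambda)$.

Let $\mathcal U$ be the set of minimal, filling, uniquely ergodic foliations. It has full measure [Ma1], and $m$ is $G$-ergodic [Ma2]. We use three further results.

**(B1)** [GM, My1, My2] The Gardiner–Masur compactification $\overline{\mathcal T}$ is a compact metrizable $G$-space containing $\mathcal{PMF}$. For any basepoint $w\in\mathcal T$, the function
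$$J_w(p,q)=\exp\big(d(p,q)-d(w,p)-d(w,q)\big)$$
extends continuously to $\overline{\mathcal T}\times\overline{\mathcal T}$, with
$$J_w(p,[\lambda])=e^{-d(w,p)}\sqrt{\frac{\mathrm{Ext}_p\lambda}{\mathrm{Ext}_w\lambda}},\qquad J_w([\lambda],[\zeta])=\frac{i(\lambda,\zeta)}{\sqrt{\mathrm{Ext}_w\lambda\;\mathrm{Ext}_w\zeta}}.$$
If $\lambda\in\mathcal U$ and $J_w(p,[\lambda])=0$, then $p=[\lambda]$.

It follows that if $p_n\to[\lambda]$, then
$$d(p_n,w')-d(p_n,w)\to\tfrac12\log\frac{\mathrm{Ext}_{w'}\lambda}{\mathrm{Ext}_w\lambda}.\tag{10}$$
If also $\lambda\in\mathcal U$, every sequence at bounded distance from $(p_n)$ has the same limit.

**(B2)** [GM] The equality $i(\lambda,\zeta)^2=\mathrm{Ext}_w\lambda\,\mathrm{Ext}_w\zeta$ holds only if $\lambda$ and $\zeta$ are, up to scale, the vertical and horizontal foliations of a quadratic differential on $w$. A quadratic differential, together with its underlying point of $\mathcal T$, is determined by its two measured foliations.

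**(B3)** (Mirzakhani; Erlandsson–Souto [ES].) Let $\sigma$ be the sum of the curves of a marking, viewed as a geodesic current. Then $L^{-h}\sum_{f\in G}\delta_{f\sigma/L}$ converges vaguely to $c_\sigma m$ as $L\to\infty$, for some $c_\sigma>0$.

For closed surfaces, the next proposition is a form of the bisector theorem of [ABEM]. To cover punctured surfaces too, we deduce it from (B3), in the spirit of Rafi and Souto [RS].

**Proposition 7.1.** *There is $c_S>0$, independent of $X$, such that, vaguely on $\overline{\mathcal T}\times\overline{\mathcal T}\times\mathbb R$ as $r\to\infty$,*
$$e^{-hr}\sum_{f\in G}\delta_{(fX,\,f^{-1}X,\,|f|-r)}\longrightarrow c_S\;\nu\otimes\nu\otimes he^{hs}ds.$$

*Proof.* Add the nonzero current $e^{-r}f\sigma$ as a fourth coordinate. By (M3), it stays in a compact set of nonzero currents exactly when $|f|-r$ stays bounded. By Lemma 3.3 the resulting measures are precompact. Let $M$ be a subsequential limit, with coordinates $(p,q,s,\vartheta)$. Its $\vartheta$-marginal is $c_\sigma m$, and its $(p,q,s)$-marginal is symmetric in $p$ and $q$.

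For every curve $\alpha$,
$$J_X(fX,[f\alpha])=O_\alpha(e^{-|f|}).\tag{11}$$
Suppose $e^{-r_n}f_n\sigma\to\vartheta\in\mathcal U$. After passing to a subsequence, some curve $\alpha$ of $\sigma$ has $[f_n\alpha]\to[\vartheta]$. Then (11) and (B1) give $f_nX\to[\vartheta]$. So $M$-almost everywhere $p=[\vartheta]$ is a point $\lambda\in\mathcal U$. By symmetry, $q$ is almost everywhere a point $\zeta\in\mathcal U$. Here $\lambda$ and $\zeta$ are normalized by $\mathrm{Ext}_X=1$.

Along a sequence converging to such a point, (11) gives $[f_n\alpha]\to[\lambda]$ for every $\alpha$. Also, by (B1),
$$e^{-|f_n|}\sqrt{\mathrm{Ext}_X(f_n\alpha)}=e^{-|f_n|}\sqrt{\mathrm{Ext}_{f_n^{-1}X}(\alpha)}\to i(\zeta,\alpha).$$
Hence $\vartheta=e^s\,i(\zeta,\sigma)\,\lambda$ almost everywhere.

Replacing $f$ by $uf$ applies $u$ to the fourth coordinate and moves $f^{-1}X$ a bounded distance. So the $(\zeta,\vartheta)$-marginal of $M$ is invariant under $G$ acting on $\vartheta$ alone. Restricting $\zeta$ to a Borel set therefore gives an invariant measure in $\vartheta$ bounded by $c_\sigma m$. By ergodicity, the marginal is $\nu'\otimes c_\sigma m$ for some probability measure $\nu'$. In the coordinates $(\lambda,\zeta,s)$, this is
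$$c_\sigma\,d\nu(\lambda)\otimes i(\zeta,\sigma)^h\,d\nu'(\zeta)\otimes he^{hs}ds.$$

Symmetry forces $i(\cdot,\sigma)^h\nu'=c'\nu$ for a constant $c'$. Since $\nu'$ has mass one, $1/c'=m\{i(\cdot,\sigma)\le1\}$. Thus all subsequential limits agree, with $c_S=c_\sigma c'$. The marking $\sigma$ can be chosen independently of $X$. ∎

Let $\Omega=\{[\lambda]:\lambda\in\mathcal U,\ \varphi[\lambda]\ne[\lambda]\}$.

**Lemma 7.2.** *If $\varphi$ acts nontrivially on $\mathcal T$, then $\Omega$ has full measure. For $[\lambda]\in\Omega$, the point $\mathrm{mid}(p)$ converges in $\mathcal T$ as $p\to[\lambda]$.*

*Proof.* The map $\varphi$ is piecewise linear on $\mathcal{MF}$. Suppose it projectively fixes a set of positive measure. Then one of its linear pieces has an eigenspace of full dimension, so $\varphi$ fixes an open subset of $\mathcal{PMF}$ pointwise.

Take finitely many simple closed curves whose lengths determine points of $\mathcal T$. A high power of a suitable pseudo-Anosov map carries all of them into this open set. A conjugate of $\varphi$ then fixes each of these curves, so it acts trivially on $\mathcal T$. This is a contradiction, and the first statement follows.

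Now let $p_n\to[\lambda]\in\Omega$. Pass to a subsequence along which $w_n=\mathrm{mid}(p_n)$ converges to some $w\in\overline{\mathcal T}$. We have
$$d(p_n,w_n)=\tfrac12d(p_n,\varphi p_n)\le d(X,p_n)+O(1),$$
and likewise for $\varphi p_n$. So both $J_X(p_n,w_n)$ and $J_X(\varphi p_n,w_n)$ are $O(e^{-d(X,w_n)})$. If $w$ were a boundary point, (B1) would give $[\lambda]=w=\varphi[\lambda]$. Hence $w\in\mathcal T$.

Since the $w_n$ are midpoints, (B1) and (10) give
$$i(\lambda,\varphi\lambda)=\mathrm{Ext}_w\lambda=\mathrm{Ext}_w\varphi\lambda.$$
By (B2), $w$ carries the quadratic differential with foliations $\lambda$ and $\varphi\lambda$. This determines $w$, so the limit exists. ∎

Write $\mathrm{mid}(\lambda)$ for this limit. It defines a continuous $Z$-equivariant map $\Omega\to\mathcal T$.

## 8. Proof of Theorem A

Suppose $f_nX\to\lambda\in\Omega$ and $f_n^{-1}X\to\zeta\in\mathcal{PMF}$, both normalized by $\mathrm{Ext}_X=1$. Then $f_nY\to\lambda$ as well. By (10) and (B1),
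$$\begin{aligned}
d(X,f_nY)&=|f_n|+\tfrac12\log\mathrm{Ext}_Y\zeta+o(1),\\
d(X,\varphi f_nY)&=d(X,f_nY)+\tfrac12\log\mathrm{Ext}_X\varphi\lambda+o(1),\\
\log J_X(f_nX,\varphi f_nY)&=\log i(\lambda,\varphi\lambda)-\tfrac12\log\mathrm{Ext}_X\varphi\lambda+o(1).
\end{aligned}$$
Combining these with the definition of $J_X$ gives
$$d(X,f_n^{-1}\varphi f_nY)=2|f_n|+\log i(\lambda,\varphi\lambda)+\tfrac12\log\mathrm{Ext}_Y\zeta+o(1).\tag{12}$$
This is the analogue of the displacement formula in [BP, §5].

Since $Z$ acts properly on $\mathcal T$, there is a continuous $\chi:\mathcal T\to[0,1]$ with $\sum_{z\in Z}\chi(zp)=1$, whose support meets $ZC$ in a compact set for every compact $C$. Conjugates of $\varphi$ correspond to cosets $Zf$, so
$$N_\varphi(X,Y,R)=\sum_{f\in G}\chi(\mathrm{mid}(fX))\;\mathbf 1\{d(X,f^{-1}\varphi fY)\le R\}.$$
The function $\omega=\chi\circ\mathrm{mid}$ on foliations has the property required in the definition of $V(\varphi)$.

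Choose continuous $Z$-invariant functions $\beta_k:\mathcal T\to[0,1]$ that equal $1$ within distance $k$ of $ZX$ and vanish beyond distance $k+1$. Let $N_k(R)$ be the sum above with $\chi$ replaced by the compactly supported function $\chi_k=\chi\beta_k$. Proposition 6.2 gives
$$0\le N_\varphi(X,Y,R)-N_k(R)\le\delta_k\,e^{h(R+d(X,Y))/2}.\tag{13}$$

Put $r=R/2$ and $s=|f|-r$. A nonzero term of $N_k(R)$ has $\mathrm{mid}(fX)$ in a fixed compact set, and $d(fX,\mathrm{mid}(fX))\le r+\frac12d(X,Y)$. So $s$ is bounded above, independently of $R$. The terms with $s<-C$ contribute $O(e^{-hC}e^{hr})$, by Lemma 3.3.

By Lemma 7.2 and (12), the summand converges to
$$\chi_k(\mathrm{mid}(\lambda))\;\mathbf 1\{2s+\log i(\lambda,\varphi\lambda)+\tfrac12\log\mathrm{Ext}_Y\zeta\le0\}$$
whenever $(fX,f^{-1}X,|f|-r)$ converges to a point $(\lambda,\zeta,s)$ outside a fixed null set. Apply Proposition 7.1 with the extended continuous mapping theorem, and integrate in $s$. This gives
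$$\lim_{R\to\infty}e^{-hR/2}N_k(R)=c_S\int\frac{\chi_k(\mathrm{mid}(\lambda))}{i(\lambda,\varphi\lambda)^{h/2}}\,d\nu(\lambda)\int\frac{d\nu(\zeta)}{(\mathrm{Ext}_Y\zeta)^{h/4}}.$$

By the definition of $\nu$, the second integral is $\Xi(X,Y)$. As $k\to\infty$, the first increases to
$$\int\frac{\omega(\lambda)}{i(\lambda,\varphi\lambda)^{h/2}}\,d\nu(\lambda)=\int_{i(\lambda,\varphi\lambda)\le1}\omega\,dm=V(\varphi).$$
This is positive because $\omega$ is not almost everywhere zero. It is finite by the upper bound in Proposition 6.2. Letting $k\to\infty$ in (13) proves
$$\lim_{R\to\infty}e^{-hR/2}N_\varphi(X,Y,R)=c_S\,V(\varphi)\,\Xi(X,Y).$$

Finally, $\nu$ has total mass $\Xi(X,X)$. So Proposition 7.1 and Lemma 3.3 identify $c_S$ with the constant in the unrestricted count. ∎
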